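\documentclass{article}
\usepackage{fullpage,times,natbib,amsthm,amsmath,amssymb,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[1]{\left\langle#1\right\rangle}

\title{On the Deterministic Complexity of Rounding Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how tightly a deterministic algorithm can sandwich a convex body in $\R^d$ between two homothetic ellipsoids, given a separation oracle. John's theorem guarantees the ratio $d$, whereas the best known deterministic polynomial-time algorithms, which date to the 1980s, achieve $d^{3/2}$ up to a logarithmic factor. We show that the correct exponent is $1$: for every fixed $\zeta>0$, the ratio $O(d^{1+\zeta})$ is achievable deterministically in polynomial time. Moreover, polynomially many deterministic queries suffice for the ratio $(1+\zeta)d$, which is optimal including the leading constant, or for twice that ratio if the ellipsoids must be concentric. Our algorithm applies the derandomized search for Goldstein stationary points of \citet{KS22} to a nonsmooth nonconvex potential, whose stationarity certificates take the role of John's decomposition of the identity.
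\end{abstract}

\section{Introduction}

Many algorithms for a convex body $K\subset\R^d$ begin by \emph{rounding} it, that is, by finding an ellipsoid inside $K$ whose dilation by a moderate factor covers $K$. Examples include integer programming in fixed dimension \citep{Len83} and volume estimation \citep{DFK91}. By the theorem of \citet{John48}, the factor $d$ is always enough, and for a simplex nothing smaller will do.

When $K$ is given by an oracle, deterministic algorithms fall well short of this bound. The shallow-cut ellipsoid method attains $(d+1)\sqrt d$ in polynomial time (\citealp{Lov86}; \citealp[Theorem 4.6.1]{GLS88}), and the polytopes of \citet{Koc94} save a further factor of $\sqrt{\log d}$. To our knowledge, the exponent $3/2$ has never been improved for deterministic algorithms, even if only oracle calls are counted. The ratio $O(d)$ is known in three other settings: for explicitly given polytopes \citep{KT93}, for centrally symmetric bodies \citep{GLS88}, and for randomized algorithms, which bring $K$ into nearly isotropic position by sampling \citep{KLS97}.

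There is a natural reason to suspect that $3/2$ is the truth. Symmetric bodies admit the ratio $\sqrt d$, yet the lower bound of \citet{BF87} forces deterministic polynomial algorithms to settle for $\Omega(d/\log d)$ on them. Thus determinism costs a factor of about $\sqrt d$, and asymmetry costs another. Must the two be paid together?

We show that the answer is no. First, we give a deterministic polynomial-time algorithm with ratio $O(d^{1+\zeta})$ for any fixed $\zeta>0$. Next, we show that polynomially many deterministic queries achieve the ratio $(1+\zeta)d$. This settles the question in the oracle complexity model, and settles the exponent in the Turing model.

Our approach comes from nonsmooth optimization. \citet{KS22} showed that a point with a small subgradient cannot be found in any bounded number of queries, even for convex functions. They also showed that a small \emph{convex combination of nearby gradients}, in the sense of \citet{Gol77} and \citet{Zha20}, can be found deterministically if the function is even slightly smooth. The idea is to replace the random line search of \citet{Zha20} with a bisection, a subroutine due to \citet{Dav22}. Some regularity is essential here, since for general Lipschitz functions the deterministic complexity is exponential in the dimension \citep{Kor26,DY26}. Now, John's optimality conditions say precisely that a certain convex combination of gradients vanishes. We construct a potential on ellipsoids that can be evaluated with few queries, is regular enough for the bisection, and for which a small convex combination of nearby gradients already implies John's bound.

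The potential averages a gauge over a Gaussian-like set of vectors. In this respect it is related to the $\ell$-position \citep{FTJ79}, which \citet{DV12} approximated deterministically, in superexponential time, by discretizing the Gaussian measure. The difference is that our average need not approximate any Gaussian integral of the gauge. It only has to behave well on linear functions.

Section~\ref{sec:prelim} fixes notation and the model. Section~\ref{sec:poly} presents the polynomial-time result and the reduction behind it, and Section~\ref{sec:opt} presents the optimal ratio. Section~\ref{sec:disc} lists what remains open. All proofs are collected in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $\norm{\cdot}$ for the Euclidean norm of a vector and the operator norm of a matrix, $\B$ for the closed unit ball of $\R^d$, and $s_+=\max\{s,0\}$. Pairs $\theta=(b,X)\in\R^d\times\R^{d\times d}$ carry the Euclidean norm $\norm{\theta}^2=\norm{b}^2+\norm{X}_F^2$. For a finite multiset $G$, the symbol $\E_g$ denotes the average over $g\in G$. Logarithms are natural.

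\paragraph{Convex bodies.}
A convex body is a compact convex set with nonempty interior. If the origin is interior to $K$, its polar is $K^\circ=\{a:\inner{a,x}\le1\text{ for all }x\in K\}$ and its gauge is $p_K(y)=\inf\{t>0:y\in tK\}$. The bipolar theorem gives $K-b=\{y:\inner{a,y}\le1-\inner{a,b}\text{ for all }a\in K^\circ\}$. Hence, for every interior point $b$,
\begin{equation}\label{eq:gauge}
p_{K-b}(y)=\max_{a\in K^\circ}\frac{\inner{a,y}}{1-\inner{a,b}}~.
\end{equation}
A \emph{$\lambda$-rounding} of $K$ consists of points $c,c'$ and an invertible matrix $A$ such that
\[
c+A\B~\subset~K~\subset~c'+\lambda A\B~.
\]
It is \emph{concentric} if $c'=c$. Since $c\in c'+\lambda A\B$, every $\lambda$-rounding yields the concentric $2\lambda$-rounding $(c,c,A)$. For a simplex, the smallest enclosing ellipsoid has $d^d$ times the volume of the largest inscribed one. So every rounding of a simplex, concentric or not, has $\lambda\ge d$.

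\paragraph{Algorithms and complexity.}
The algorithm receives rationals $0<r\le R$ with $r\B\subset K\subset R\B$, and a \emph{weak separation oracle}. Given $z\in\Q^d$ and a rational $\tau>0$, the oracle either \emph{accepts}, asserting that $\mathrm{dist}(z,K)\le\tau$, or \emph{rejects}, returning $h\in\Q^d$ with $\norm{h}\ge1$ and $\inner{h,x}\le\inner{h,z}+\tau$ for all $x\in K$. As usual, the length of an answer is polynomial in the length of the query, and running time is measured in bit operations. If the center of the inner ball is not given, a suitable one can be found by the ellipsoid method. Weak membership and weak optimization oracles are polynomially equivalent to ours for such bodies \citep[Chapter 4]{GLS88}.

\section{Rounding in polynomial time}\label{sec:poly}

Our first result brings the exponent arbitrarily close to $1$.

\begin{theorem}\label{thm:poly}
For every even $k\ge4$, there is a deterministic algorithm that computes a concentric $O(\sqrt k\,d^{1+1/(k-1)})$-rounding of any convex body in $\R^d$, $d\ge2$. Its running time is $d^{O(k)}$ times a polynomial in the encoding length of $r$ and $R$.
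\end{theorem}

Already $k=4$ gives the ratio $O(d^{4/3})$. The algorithm examines $K$ through affine images of a fixed set of vectors, of which we need two properties.

\begin{definition}\label{def:test}
Let $\alpha\in(0,1]$, $\rho\ge1$ and $\xi\in(0,\frac1{100}]$ be rational. A finite multiset $G\subset\Q^d$ is an \emph{$(\alpha,\rho,\xi)$-test set} if every unit vector $u$ satisfies
\[
\text{\rm(T1)}\quad \E_g(\inner{u,g}-1)_+\ge4\alpha~,
\qquad\qquad
\text{\rm(T2)}\quad \E_g(\inner{u,g}-\rho)_+\le\frac{\xi\alpha}{d}~.
\]
\end{definition}

In words, $G$ has noticeable mass beyond distance $1$ in every direction, and far less mass beyond distance $\rho$. The following reduction is our main technical result.

\begin{proposition}\label{prop:main}
There is a deterministic algorithm that, given an $(\alpha,\rho,\xi)$-test set $G$ and a rational $D\ge\rho$ with $G\subset D\B$, computes a $(1+22\xi)\rho d$-rounding of $K$ using $\poly(d,|G|,D,1/\alpha,1/\xi)\cdot\log(2R/r)$ oracle calls. Its running time is polynomial in these parameters and in the encoding length of the input.
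\end{proposition}

The proof is deferred to Section~\ref{sec:proofs}, and its idea is as follows. The classical method insists that all of its test points lie in $K$. The convex hull of polynomially many points is far from round, and this is where $\sqrt d$ is lost. We allow test points to stick out of $K$ and charge them linearly, through the potential
\begin{equation}\label{eq:potential}
\Phi(c,A):=\frac{P(c,A)}{\alpha}-\frac1d\log|\det A|~,
\qquad
P(c,A):=\E_g\big(p_{K-c}(Ag)-1\big)_+~.
\end{equation}
By (T1), the ellipsoid $c+A\B$ lies in $K$ whenever $P<4\alpha$.

For the outer containment, take coordinates in which $(c,A)=(0,I)$. Stationarity of $\Phi$ provides weights $\mu_i$, test vectors $g_i$ and normals $a_i\in K^\circ$ with $d\sum_i\mu_ig_ia_i^\top\approx I$. Every $x\in K$ can then be written as
\[
x~\approx~d\sum_i\mu_ig_i~-~d\sum_i\mu_i(1-\inner{a_i,x})\,g_i~.
\]
The first sum does not depend on $x$. The second has nonnegative coefficients of total mass at most about $1$, by stationarity with respect to the center. Since the charge is linear, no single test vector carries much weight. Therefore (T2) bounds the second sum by about $\rho$, although the individual vectors $g_i$ may have length $\sqrt d$.

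The potential is nonsmooth, and in general nonconvex, because the gauge is measured from a moving center. However, Eq.~(\ref{eq:gauge}) shows that it is locally a maximum of smooth functions, which is all that the bisection requires. The argument above also survives when stationarity is relaxed to a small convex combination of nearby gradients. Theorem~\ref{thm:poly} follows by taking $G$ to be a rescaled $k$-wise independent family of sign vectors.

\section{The optimal ratio}\label{sec:opt}

Better test sets remove the remaining loss, down to the leading constant.

\begin{theorem}\label{thm:opt}
Fix $\zeta\in(0,1)$.
\begin{enumerate}
\item There is a deterministic algorithm that computes a $(1+\zeta)d$-rounding of any convex body in $\R^d$ using $\poly(d)\cdot\log(2R/r)$ oracle calls. It runs in polynomial time when supplied with a test set of polynomial size that depends only on $d$ and $\zeta$.
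\item Without being supplied a test set, a deterministic algorithm computes such a rounding in time $d^{O(\log\log d)}$ times a polynomial in the encoding length of $r$ and $R$.
\end{enumerate}
In both cases one also obtains a concentric $2(1+\zeta)d$-rounding.
\end{theorem}

The simplex shows that $1+\zeta$ cannot be replaced by a constant below $1$, whatever the number of queries. To see why the theorem holds, consider the marginal of a uniformly random unit vector. At distance $\sqrt{\log(d)/(\xi d)}$ from the origin its tail is still inverse-polynomial, yet the tail drops by a factor of about $d$ when the distance grows by a factor of $1+\xi$. After rescaling, any point set with inverse-polynomial discrepancy for spherical caps is thus a test set with $\rho=1+\xi$. Such sets of polynomial size exist, and slightly larger ones are explicit \citep{KM15}.

\section{Discussion}\label{sec:disc}

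We have shown that deterministic oracle algorithms can essentially attain John's bound for general convex bodies. Combined with the lower bound of \citet{BF87}, this means that central symmetry improves their worst-case ratio by at most a logarithmic factor.

Two gaps remain. First, we do not obtain the ratio $O(d)$ by a uniform algorithm in strictly polynomial time. We obtain either $O(d^{1+\zeta})$ in polynomial time, or $(1+\zeta)d$ in time $d^{O(\log\log d)}$. By Proposition~\ref{prop:main}, what is missing is only an explicit test set of polynomial size with $\rho=O(1)$ and $\alpha\ge1/\poly(d)$, which is a question about pseudorandomness for halfspaces and does not involve $K$. Second, for concentric ellipsoids our constant is $2+o(1)$ as $\zeta\to0$, compared with the constant $1$ in John's theorem. We have also made no attempt to optimize the degrees of the polynomials.

\section{Proofs}\label{sec:proofs}

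\subsection{Proof of Proposition~\ref{prop:main}}

We first describe the search for a descent step or a certificate. Algorithm~\ref{alg:search} is the derandomized inner loop of \citet{KS22}, whose ingredients go back to \citet{Wol75}, \citet{Zha20} and \citet{Dav22}. We need it for a maximum of smooth functions with inexact evaluations, so we include a proof.

Let $\delta,\epsilon,L,H>0$ be rational, with $\epsilon\le L$. On the ball $\norm{\theta}\le\delta$ of a Euclidean space, let $\varphi=\max_\sigma\varphi_\sigma$, where each $\varphi_\sigma$ is twice continuously differentiable with $\norm{\nabla\varphi_\sigma}\le L$ and $\norm{\nabla^2\varphi_\sigma}\le H$. Let $\ell$ be the largest of $\delta,\delta/2,\delta/4,\dots$ with $H\ell\le\epsilon/8$, and put $\eta=\epsilon\ell/48$. An \emph{evaluation} at $\theta$ returns a number $\hat\varphi(\theta)$ and a gradient $\nabla\varphi_\sigma(\theta)$, for some index $\sigma$, such that
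\begin{equation}\label{eq:eval}
|\hat\varphi(\theta)-\varphi(\theta)|\le\eta~,\qquad \varphi_\sigma(\theta)\ge\varphi(\theta)-\eta~.
\end{equation}
Answers are stored, so that each point has a single value $\hat\varphi(\theta)$.

\begin{algorithm}[ht]
\caption{$\mathrm{DescentOrCertificate}(\varphi)$}\label{alg:search}
\begin{algorithmic}
\State $w\gets$ the gradient returned at $0$, \quad $\omega\gets\epsilon^2/(8L^2)$
\While{$\norm{w}>\epsilon$}
\State $v\gets w/\norm{w}$, rounded toward zero on a fixed rational grid, with error at most $\epsilon/(8L)$
\If{$\hat\varphi(-\delta v)\le\hat\varphi(0)-\delta\epsilon/4$} \Return the step $-\delta v$
\EndIf
\State $[s,s']\gets[0,\delta]$
\While{$s'-s>\ell$}
\State replace $[s,s']$ by a half $[z,z']$ of it that minimizes $\hat\varphi(-zv)-\hat\varphi(-z'v)$
\EndWhile
\State $u\gets$ the gradient returned at $-s'v$, \quad $w\gets(1-\omega)w+\omega u$
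\EndWhile
\State \Return the certificate $w$, with its representation as a convex combination
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:search}
Algorithm~\ref{alg:search} makes $O\big(\frac{L^2}{\epsilon^2}\log(\frac{2L}{\epsilon})\log(2+\frac{H\delta}{\epsilon})\big)$ evaluations. It returns either a step $\theta$ with $\norm{\theta}\le\delta$ and $\varphi(\theta)\le\varphi(0)-\delta\epsilon/8$, or a convex combination $w$ of returned gradients with $\norm{w}\le\epsilon$.
\end{lemma}

\begin{proof}
A returned step decreases $\varphi$ by at least $\delta\epsilon/4-2\eta\ge\delta\epsilon/8$. If no step is returned, then
\[
\hat\varphi(-sv)-\hat\varphi(-s'v)\le(s'-s)\epsilon/4
\]
holds for $[s,s']=[0,\delta]$, and each halving preserves this inequality. At the end $s'-s=\ell$. Let $\sigma$ be the index used at $-s'v$. Since $\norm{v}\le1$,
\[
\varphi(-sv)\ge\varphi_\sigma(-sv)\ge\varphi_\sigma(-s'v)+\ell\inner{u,v}-\tfrac12H\ell^2
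\ge\varphi(-s'v)-\eta+\ell\inner{u,v}-\tfrac12H\ell^2~.
\]
Consequently $\inner{u,v}\le\epsilon/4+3\eta/\ell+H\ell/2\le3\epsilon/8$. The rounding of $v$ contributes at most $\epsilon/8$, so $\inner{u,w}\le\epsilon\norm{w}/2\le\norm{w}^2/2$. Using $\norm{u-w}\le2L$ and $4\omega L^2=\epsilon^2/2\le\norm{w}^2/2$, we get
\[
\norm{w+\omega(u-w)}^2\le\norm{w}^2-\omega\norm{w}^2+4\omega^2L^2\le(1-\omega/2)\norm{w}^2~.
\]
Initially $\norm{w}\le L$. Hence there are $O(\omega^{-1}\log(2L/\epsilon))$ passes through the outer loop, each with $O(1+\log(\delta/\ell))$ evaluations.
\end{proof}

We now turn to the potential in Eq.~(\ref{eq:potential}), which is defined whenever $c$ is interior to $K$ and $A$ is invertible. For such a pair, write $Q:=A^{-1}(K-c)$, so that $P(c,A)=\E_g(p_Q(g)-1)_+$.

\begin{lemma}\label{lem:inner}
If $P(c,A)<4\alpha$, then $Q^\circ\subset\B$, and therefore $\B\subset Q$.
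\end{lemma}

\begin{proof}
Suppose that $a\in Q^\circ$ has $\norm{a}>1$, and let $u=a/\norm{a}$. Then
\[
(p_Q(g)-1)_+\ge(\inner{a,g}-1)_+\ge(\inner{u,g}-1)_+~.
\]
By (T1) this gives $P(c,A)\ge4\alpha$, a contradiction. The second inclusion follows by taking polars.
\end{proof}

Fix the parameters
\[
\delta:=\frac{\xi}{D}~,\qquad \epsilon:=\frac{\xi}{\rho d}~,\qquad L:=\frac{4D}{\alpha}~,\qquad H:=\frac{6D}{\alpha}~,
\]
and note that $\delta\le\xi\le\frac1{100}$. Assume that $\B\subset Q$. For $\theta=(b,X)$ with $\norm{\theta}\le\delta$, define
\begin{align*}
\varphi(\theta)&:=\Phi\big(c+Ab,\,A(I+X)\big)+\tfrac1d\log|\det A|\\
&\phantom{:}=\tfrac1\alpha\E_g\big(p_{Q-b}((I+X)g)-1\big)_+-\tfrac1d\log\det(I+X)~.
\end{align*}
An index $\sigma$ assigns to each $g\in G$ a bit $q_g\in\{0,1\}$ and a vector $a_g\in Q^\circ$. Put
\begin{equation}\label{eq:piece}
t_g(\theta):=\frac{\inner{a_g,(I+X)g}}{1-\inner{a_g,b}}~,\qquad
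\varphi_\sigma(\theta):=\tfrac1\alpha\E_g\big[q_g(t_g(\theta)-1)\big]-\tfrac1d\log\det(I+X)~.
\end{equation}
By Eq.~(\ref{eq:gauge}) we have $\varphi=\max_\sigma\varphi_\sigma$.

\begin{lemma}\label{lem:eval}
Assume that $\B\subset Q$. On the ball $\norm{\theta}\le\delta$, every $\varphi_\sigma$ satisfies $\norm{\nabla\varphi_\sigma}\le L$ and $\norm{\nabla^2\varphi_\sigma}\le H$. Moreover, $O(|G|\log\frac{2D}{\alpha\eta})$ oracle calls suffice to compute, at any rational $\theta$ in this ball, an index $\sigma$ such that for every $g$,
\begin{equation}\label{eq:active}
q_g=1\implies t_g(\theta)\ge1~,\qquad
q_g(t_g(\theta)-1)\ge\big(p_{Q-b}((I+X)g)-1\big)_+-\alpha\eta/2~.
\end{equation}
In particular, evaluations in the sense of Eq.~(\ref{eq:eval}) can be implemented.
\end{lemma}

\begin{proof}
Recall that $\norm{a_g}\le1$. Along any unit direction, $t_g$ is a ratio of two affine functions. The numerator has absolute value at most $1.01D$ and slope at most $D$. The denominator is at least $0.99$ and has slope at most $1$. The quotient rule bounds the first and second derivatives of $t_g$ by $2.1D$ and $4.2D$, respectively. Those of $\frac1d\log\det(I+X)$ are bounded by $1.1$. As $D/\alpha\ge1$, the first claim follows.

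Next, the oracle for $K$ yields one for $Q$. Let $\Lambda\ge\norm{A^{-1}}$ be rational. To answer $(z,\tau)$, query $(c+Az,\tau/\Lambda)$, and replace a returned vector $h$ by $\Lambda A^\top h$.

Fix $g$, and let $y=(I+X)g$, $p=p_{Q-b}(y)$ and $\tau=\alpha\eta/(18D)$. Since $(1-\delta)\B\subset Q-b$, we have $p\le2D$. For $t\in[1,2D]$, consider the query $z=b+y/t$ with tolerance $\tau$.
\begin{itemize}
\item If it is accepted, then $\inner{a,z}\le1+\tau$ for all $a\in Q^\circ$. By Eq.~(\ref{eq:gauge}), $p\le t(1+2\tau)\le t+4D\tau$.
\item If it is rejected with vector $h$, then $\inner{h,z}+\tau\ge\max_{x\in Q}\inner{h,x}\ge\norm{h}\ge1$. Thus $a:=h/(\inner{h,z}+\tau)$ lies in $Q^\circ$ and satisfies $\inner{a,z}\ge1-\tau$. It follows that $\inner{a,y}/(1-\inner{a,b})\ge t(1-2\tau)\ge t-4D\tau$.
\end{itemize}
If $t=1$ is accepted, set $q_g=0$ and $a_g=0$. Otherwise bisect $[1,2D]$, keeping a rejected left endpoint and a right endpoint that is accepted or equal to $2D$, until the interval has length at most $D\tau$. The vector $a_g$ obtained at the left endpoint satisfies $t_g(\theta)\ge p-9D\tau$. Set $q_g=1$ exactly when $t_g(\theta)\ge1$. In all cases Eq.~(\ref{eq:active}) holds, because $9D\tau=\alpha\eta/2$.

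Finally, Eq.~(\ref{eq:active}) gives $\varphi(\theta)-\eta/2\le\varphi_\sigma(\theta)\le\varphi(\theta)$. We let $\hat\varphi(\theta)$ be a rational number within $\eta/2$ of $\varphi_\sigma(\theta)$. The gradient $\nabla\varphi_\sigma(\theta)$ is rational and is computed exactly.
\end{proof}

The next lemma is the counterpart of John's theorem for Goldstein certificates.

\begin{lemma}\label{lem:outer}
Assume that $\B\subset Q$. Let $w=\sum_j\pi_j\nabla\varphi_{\sigma_j}(\theta_j)$ be a convex combination with $\norm{w}\le\epsilon$, where $\norm{\theta_j}\le\delta$ and each pair $(\sigma_j,\theta_j)$ satisfies Eq.~(\ref{eq:active}). Then one can compute from these data a vector $m$ such that $Q\subset m+(1+22\xi)\rho d\,\B$.
\end{lemma}

\begin{proof}
Write $\theta_j=(b_j,X_j)$ and $w=(w_b,w_X)$. Let $i=(j,g)$ range over the pairs for which $\sigma_j$ has $q_g=1$. Let $g_i=g$, let $a_i$ be the vector that $\sigma_j$ assigns to $g$, and let $t_i\ge1$ be the corresponding value $t_g(\theta_j)$. Define
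\[
\mu_i:=\frac{\pi_j}{\alpha|G|\,(1-\inner{a_i,b_j})}\ge0~,\qquad
m:=d\sum_i\mu_ig_i~,\qquad
M:=d\sum_i\mu_ig_ia_i^\top~.
\]
Differentiating Eq.~(\ref{eq:piece}) gives
\[
w_b=\sum_i\mu_it_ia_i~,\qquad
w_X=\sum_i\mu_ia_ig_i^\top-\frac1d\sum_j\pi_j(I+X_j)^{-\top}~.
\]
The second identity implies
\begin{equation}\label{eq:M}
\norm{M-I}\le d\epsilon+\frac{\delta}{1-\delta}\le3\xi~,
\end{equation}
and taking the trace, $\sum_i\mu_i\inner{a_i,g_i}\le1+3\xi$. On the other hand, as $t_i\ge1$,
\[
\inner{a_i,g_i}=t_i(1-\inner{a_i,b_j})-\inner{a_i,X_jg_i}\ge t_i(1-\delta)-\delta D\ge(1-2\xi)t_i~.
\]
Therefore
\begin{equation}\label{eq:mass}
\sum_i\mu_i\le\sum_i\mu_it_i\le\frac{1+3\xi}{1-2\xi}\le1+6\xi~.
\end{equation}

For each fixed $g\in G$, the weights $\mu_{(j,g)}$ sum to at most $2/(\alpha|G|)$. So for any numbers $s_i\in[0,S]$ and any unit vector $u$, property (T2) yields
\[
\sum_i\mu_is_i\inner{u,g_i}\le\rho\sum_i\mu_is_i+S\sum_i\mu_i(\inner{u,g_i}-\rho)_+
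\le\rho\sum_i\mu_is_i+\frac{2\xi S}{d}~.
\]
Maximizing over $u$, we obtain
\begin{equation}\label{eq:key}
\Big\|d\sum_i\mu_is_ig_i\Big\|\le\rho d\sum_i\mu_is_i+2\xi S~.
\end{equation}
With $s_i=1$, this and Eq.~(\ref{eq:mass}) show that $\norm{m}\le(1+8\xi)\rho d$.

Now fix $x\in Q$ and take $s_i:=1-\inner{a_i,x}$. Since $a_i\in Q^\circ\subset\B$, we have $0\le s_i\le1+\norm{x}$. Since $t_i\ge1$,
\[
\sum_i\mu_is_i\le\sum_i\mu_it_is_i=\sum_i\mu_it_i-\inner{w_b,x}\le1+6\xi+\epsilon\norm{x}~.
\]
Also $m-Mx=d\sum_i\mu_is_ig_i$. By Eq.~(\ref{eq:key}) and $\rho d\epsilon=\xi$,
\[
\norm{m-Mx}\le(1+6\xi)\rho d+\xi\norm{x}+2\xi(1+\norm{x})\le(1+8\xi)\rho d+3\xi\norm{x}~.
\]
Together with Eq.~(\ref{eq:M}), this gives
\begin{equation}\label{eq:final}
\norm{x-m}\le(1+8\xi)\rho d+6\xi\norm{x}~.
\end{equation}
Adding the bound on $\norm{m}$, we find $\norm{x}\le\frac{2(1+8\xi)}{1-6\xi}\rho d\le\frac73\rho d$. Substituting this into Eq.~(\ref{eq:final}) gives $\norm{x-m}\le(1+22\xi)\rho d$.
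\end{proof}

\begin{algorithm}[ht]
\caption{$\mathrm{Round}(K,G)$}\label{alg:round}
\begin{algorithmic}
\State $(c,A)\gets(0,(r/D)I)$
\Loop
\State compute $\hat P$ with $P(c,A)-\alpha\le\hat P\le P(c,A)$ \Comment{Lemma~\ref{lem:eval} at $\theta=0$}
\If{$\hat P\ge2\alpha$} $A\gets A/2$
\EndIf
\State run $\mathrm{DescentOrCertificate}$ on the function $\varphi$ associated with $(c,A)$
\If{it returns a step $(b,X)$} $(c,A)\gets(c+Ab,\,A(I+X))$
\Else{} \Return $(c,\,c+Am,\,A)$ \Comment{$m$ as in Lemma~\ref{lem:outer}}
\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

It remains to analyze Algorithm~\ref{alg:round}. We claim that at the start of every iteration, $c$ is interior to $K$ and $P(c,A)\le7\alpha/2$. Initially this holds with $P=0$, since $AG\subset r\B$. Suppose it holds at the start of some iteration. Then $\B\subset Q$ by Lemma~\ref{lem:inner}, so Lemma~\ref{lem:eval} provides $\hat P=\E_g[q_g(t_g(0)-1)]$ with the required accuracy.
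\begin{itemize}
\item If $\hat P<2\alpha$, then $P\le3\alpha$.
\item If $\hat P\ge2\alpha$, then $P\ge2\alpha$. As $(p/2-1)_+\le(p-1)_+/2$, halving $A$ at least halves $P$, and it changes $\Phi$ by at most $-1+\log2<0$.
\end{itemize}
In both cases, Algorithm~\ref{alg:search} is called with $P\le3\alpha$, hence with $\B\subset Q$, and $\Phi$ has not increased. If it returns a step, the new center is interior because $\norm{b}<1$, and $\Phi$ decreases by at least $\delta\epsilon/8$. The quantity $P/\alpha$ then grows by at most $\frac1d\log\det(I+X)\le\delta$, which proves the claim. If it returns a certificate, Lemmas~\ref{lem:inner} and~\ref{lem:outer} show that the output is a $(1+22\xi)\rho d$-rounding.

Initially $\Phi=\log(D/r)$. At the start of each iteration we have $c+A\B\subset K\subset R\B$, so $|\det A|\le R^d$ and $\Phi\ge-\log R$. The number of iterations is thus at most $1+8\log(DR/r)/(\delta\epsilon)$. By Lemmas~\ref{lem:search} and~\ref{lem:eval}, the number of oracle calls is as stated.

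Finally, we check the encoding lengths. All evaluated points $\theta$ lie on one fixed rational grid. So each iteration multiplies a common denominator of $(c,A)$ by at most a fixed integer of polynomial length, while the entries stay bounded by $R$. Every query is formed from $c$, $A$, $\theta$, a test vector and a bisection point, and therefore has polynomial length, as do the answers and the resulting gradients. The vectors $w$ and $m$ are sums of polynomially many terms of polynomial length, and $w$ affects later queries only through the rounded vector $v$. Hence the running time is polynomial. \qed

\subsection{Proof of Theorem~\ref{thm:poly}}

A multiset $S\subset\{\pm1\}^d$ on which the coordinates are uniform and $k$-wise independent can be constructed deterministically in time $d^{O(k)}$, with $|S|\le(2d)^k$ \citep{ABI86}. Let $G=4S$, $\alpha=\frac1{32}$ and $\xi=\frac1{100}$.

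Fix a unit vector $u$, and let $Z=\inner{u,s}$ for a uniform $s\in S$. The moments of $Z$ up to order $k$ are those of a sum of fully independent signs. Thus $\E Z=0$, $\E Z^2=1$, $\E Z^4\le3$ and $\E Z^k\le k^{k/2}$. H\"older's inequality gives $\E|Z|\ge(\E Z^2)^{3/2}/(\E Z^4)^{1/2}\ge1/\sqrt3$. Hence
\[
\E(4Z-1)_+\ge4\E Z_+-1=2\E|Z|-1\ge\frac2{\sqrt3}-1\ge\frac18=4\alpha~,
\]
which is (T1). Let $\rho:=\big\lceil(3200\,d\,(4\sqrt k)^k)^{1/(k-1)}\big\rceil=O(\sqrt k\,d^{1/(k-1)})$. Then
\[
\E(4Z-\rho)_+\le\frac{\E(4Z)^k}{\rho^{k-1}}\le\frac1{3200\,d}=\frac{\xi\alpha}{d}~,
\]
which is (T2). Apply Proposition~\ref{prop:main} with $D=\rho+4d$, and pass to a concentric rounding at the cost of a factor of $2$. \qed

\subsection{Proof of Theorem~\ref{thm:opt}}

Fix a positive rational $\xi\le\zeta/100$ and let $\rho=1+\xi$, so that $(1+22\xi)\rho\le1+\zeta$. Implicit constants below may depend on $\xi$. By Proposition~\ref{prop:main}, it suffices to provide $(\alpha,\rho,\xi)$-test sets of the appropriate size, with $1/\alpha$ and $D$ polynomial in $d$.

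If $d$ is bounded by a constant, take a finite set $G\subset\rho\B\cap\Q^d$ such that $\max_g\inner{u,g}\ge1+\xi/2$ for all unit $u$. Then (T1) holds with $\alpha=\xi/(8|G|)$, and (T2) is trivial. So assume that $d$ is large. Let $\Gamma=\log(12d/\xi)$, and choose a rational $t>0$ with
\[
\Gamma\le(d-3)\xi t^2\le2\Gamma~.
\]
For large $d$ we have $d^{-1/2}\le t\le1/4$.

Let $y$ be uniform on the unit sphere. Its first coordinate has density $f(s)=c_d(1-s^2)^{(d-3)/2}$ on $[-1,1]$, where $c_d\ge1/2$ because $f$ is largest at $0$. Extend $f$ by zero, and put $T(s):=\E(y_1-s)_+=\int_0^\infty zf(s+z)\,dz$. On $[t,1)$ we have $(\log f)'\le-(d-3)t$, and therefore
\begin{equation}\label{eq:decay}
T(\rho t)\le e^{-(d-3)\xi t^2}\,T(t)\le\frac{\xi}{12d}\,T(t)~.
\end{equation}
Using $1-s\ge e^{-2s}$ for $s\in[0,\frac12]$, we also have
\[
T(t)\ge\frac{t^2}{2}f(2t)\ge\frac{t^2}{4}e^{-4(d-3)t^2}\ge\frac{t^2}4e^{-8\Gamma/\xi}=d^{-O(1)}~,
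\]
whereas $T(t)\le\E|y_1|\le d^{-1/2}\le t$. So numerical integration to inverse-polynomial accuracy yields a rational $\alpha\in[d^{-O(1)},1]$ with $5\alpha\le T(t)/t\le6\alpha$. Set $\beta:=\xi\alpha t/(4d)=d^{-O(1)}$.

Let $Y$ be a finite multiset of unit vectors with \emph{cap discrepancy} at most $\beta$. This means that for every halfspace, the fraction of $Y$ inside it differs by at most $\beta$ from the probability that $y$ lies in it. Move each point of $Y$ by at most $\beta$ to a rational point with $O(\log d)$ bits per coordinate, and divide by $t$. Call the resulting multiset $G$. It lies in $D\B$ for $D=2/t\in[\rho,2\sqrt d]$.

For a random variable $Z\le1$ and $0\le s\le 1$ we have $\E(Z-s)_+=\int_s^1\Pr[Z>z]\,dz$. Hence, for every unit $u$ and $s\in\{1,\rho\}$,
\[
\Big|\E_g(\inner{u,g}-s)_+-\frac{T(st)}{t}\Big|\le\frac{2\beta}{t}=\frac{\xi\alpha}{2d}~.
\]
For $s=1$, the average is at least $5\alpha-\alpha=4\alpha$. For $s=\rho$, Eq.~(\ref{eq:decay}) bounds it by $6\alpha\cdot\frac{\xi}{12d}+\frac{\xi\alpha}{2d}=\frac{\xi\alpha}{d}$. Thus $G$ is an $(\alpha,\rho,\xi)$-test set.

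It remains to choose $Y$. Halfspaces in $\R^d$ have VC dimension $d+1$. By the theorem of \citet{VC71}, there is a multiset $Y$ of size $O(d\beta^{-2}\log(d/\beta))=\poly(d)$ with cap discrepancy at most $\beta$. Fixing one such multiset in each dimension proves the first part.

For the second part we use the main theorem of \citet{KM15}: there is an explicit, polynomial-time computable generator with values in the unit sphere and seed length $O(\log d+\log(1/\beta)\log\log(1/\beta))$ that fools every spherical cap with error at most $\beta$. Enumerating its seeds produces a suitable $Y$ in time $d^{O(\log\log d)}$. \qed

\end{document}
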